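\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Fq{\mathbb F_q}

\begin{document}
\title{An Ax--Kochen--Ershov principle for $\Fq((t))$ in finite transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be elementarily equivalent to $\Fq((t))$, and let $F$ be a valued extension of $B$ of finite transcendence degree, with the same uniformizer and residue field. We prove that $B$ is existentially closed in $F$ if $[F:F^p]=p$. Without this last condition, existential sentences descend from $F$ to a purely inseparable extension of $B$, whose exponent depends only on the transcendence degree. The results hold in every characteristic, and resolution of singularities is not used.
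\end{abstract}
\maketitle

\section{The Theory of Laurent Series Fields}

Ax and Kochen \cite{ak}, and independently Ershov \cite{er}, proved in the 1960s that the theory of $\mathbb Q_p$ is decidable. The corresponding problem for $K=\Fq((t))$, where $q$ is a power of $p$, is still open. The natural approach is to show that a field $B$ resembling $K$ is {\it existentially closed} in a suitable extension $F$. This means that each existential sentence in the language of valued fields, with parameters from $B$, holds in $B$ if it holds in $F$. For perfect fields there is a general result.

\begin{theorem}[Kuhlmann \cite{ktame}]\label{tame}
A tame valued field is existentially closed in a valued extension whenever its value group and residue field are existentially closed in those of the extension.
\end{theorem}

Imperfection causes a real obstruction. There are henselian defectless fields, with residue field $\mathbb F_p$ and value group a $\mathbb Z$-group, which are not existentially closed in an immediate extension of transcendence degree one \cite{kel}. Further axioms are therefore required.

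\begin{definition}
A {\it $t$-field} is a valued field $(F,v)$ containing $\Fq(t)$, with residue field $\Fq$, in which $v(t)=1$ is the least positive value. Let $T$ be the theory of henselian defectless $t$-fields which satisfy two axiom schemes, parameters being allowed in both.
\begin{itemize}
\item[(T1)] Every nonempty definable set of nonnegative values has a least element.
\item[(T2)] Every definable chain of balls has a common point.
\end{itemize}
\end{definition}

The theory $T$ is recursively axiomatized, and $K$ is a model.

\begin{theorem}\label{exact}
Let $B$ be a model of $T$. If $F\supseteq B$ is a $t$-field of finite transcendence degree over $B$ with $[F:F^p]=p$, then $B$ is existentially closed in $F$.
\end{theorem}

For example, $F$ may be any $t$-field algebraic over $B(x_1^{1/p^\infty},\dots,x_n^{1/p^\infty})$, however much defect is involved. The theorem follows from a uniform statement about arbitrary $t$-fields.

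\begin{theorem}\label{main}
Let $B$ be a model of $T$ and let $F\supseteq B$ be a $t$-field of transcendence degree at most $n$. Put $e=9n(n+1)!$. Every existential sentence with parameters from $B$ which holds in $F$ also holds in $B^{1/p^e}$.
\end{theorem}

\begin{corollary}\label{sandwich}
Given an existential formula $\varphi(x)$ with $n$ quantifiers and coefficients in $\Fq[t]$, one can compute a universal formula $\psi(x)$ such that, for all tuples $a$ from $K$,
$$K\models\varphi(a)\ \Longrightarrow\ K\models\psi(a)\ \Longrightarrow\ K^{1/p^e}\models\varphi(a).$$
\end{corollary}

These results fall short of the decidability of $K$. Every model $F$ of $T$ has $[F:F^p]=p$, so Theorem~\ref{exact} verifies Robinson's test for extensions of finite transcendence degree. Decidability would follow if the finiteness assumption could be removed, and we have not been able to remove it.

\subsection{Background Results}
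Anscombe and Fehm \cite{af} decided the existential theory of $K$ without a constant for $t$. With that constant, Denef and Schoutens \cite{ds} did so assuming resolution of singularities, and the assumption was weakened in \cite{adf}; see also \cite{dit}. The report \cite{js} sketches resolution when $p$ is large compared with the dimension, and mentions a recently released formal proof for all $p$. Knaf and Kuhlmann \cite{kk} proved existential closedness after a finite constant extension, for a function field with a rational place over a large field. There the valuation is trivial on the ground field. Formulas with free variables lead instead to ground fields such as ultrapowers of $K$, whose valuations have infinite rank.

For such ground fields, the main positive results we know concern additive polynomials \cite{dk,anku}. Whether an extremal field is existentially closed in its maximal immediate extensions is Open Problem 13 in \cite{ksurvey}.

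Our proof uses separated extensions, as studied by Delon \cite{delon}, and a lifting argument in the spirit of Elkik \cite{elkik}. The use of coarsenings, together with lifting from a quotient of the valuation ring, has a precedent in the work of Jahnke and Kartas \cite{jk}. The factorial comes from comparing a degree with a dimension, as it does in Lech's inequality \cite{lech}.

\section{Valued Fields}

We write $O_F$ for the valuation ring, $F^h$ for the henselization and $\bar F$ for the algebraic closure. The value group and residue field of a valuation $w$ are $wF$ and $Fw$. Quantifier elimination for algebraically closed valued fields and model completeness for $\mathbb Z$-groups will be used freely, together with four deeper facts.

\begin{itemize}
\item[(F1)] \cite[Theorem 1.1]{kstab} Suppose $F/E$ is finitely generated, $E$ is defectless, and the transcendence degree of $F/E$ equals that of $Fw/Ew$ plus the rational rank of $wF/wE$. Then $F$ is defectless.
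\item[(F2)] \cite[Theorem 1.3]{krat} If $E$ is algebraically closed and $F/E$ is an immediate function field in one variable, then $F\subseteq E(u)^h$ for some $u\in F$.
\item[(F3)] \cite[Theorem 3.1]{gmp} Let $F$ be a function field in one variable whose exact constant field is henselian. Take finitely many distinct extensions of the valuation to $F$, each with transcendental residue extension. The genera of their residue fields sum to at most the genus of $F$.
\item[(F4)] \cite[Theorem 6.5.8, Corollary 6.5.21]{gr} For a valuation ring $O\supseteq\mathbb F_p$, the cotangent complex of $O/\mathbb F_p$ is a torsion-free module placed in degree zero.
\end{itemize}

A valued extension of a $t$-field is again a $t$-field exactly when all its elements $f,g$ satisfy
\begin{equation}\label{star}
v(f^qg-fg^q)\ge 1+(q+1)\min(vf,vg).
\end{equation}

Throughout, $B$ is a model of $T$. By (T1) its value group is a $\mathbb Z$-group, so defectlessness makes $t$ a $p$-basis. If $F\supseteq B$ is a $t$-field, then $vF/vB$ is torsion-free, and hence $B$ is algebraically closed in $F$. Also $t\notin F^p$. Thus $F/B$ is regular. If $w$ is a coarsening of $v$ with $w(t)=0$, then $(B,w)$ is henselian and defectless, $wB$ is divisible, and the same reasoning shows that $Fw/Bw$ is regular.

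\begin{definition}
Fix a bound $n$ and a quantifier-free formula $Y$ over $B$. A {\it solution field} is a finitely generated $t$-field $F\supseteq B$, of transcendence degree at most $n$, in which $Y$ has a solution. Its {\it rank} is the rational rank of $vF/vB$. It is {\it separated} if every finite-dimensional $B$-subspace has a basis whose values are distinct modulo $vB$.
\end{definition}

By adding dummy variables to $Y$, we may always write a solution field of rank $r$ as $B(\xi)$, where $\xi$ solves $Y$ and its first $r$ coordinates have values independent over $vB$. The locus $X$ of $\xi$ is a geometrically integral affine variety. Let $W_D$ be the space of polynomial functions of degree at most $D$ on $X$, and put $N_D=\dim_BW_D$.

\subsection{Separated Solutions}

\begin{proposition}\label{sep}
If $Y$ has a solution field of rank $r$ over $B$, then it has a separated solution field of rank at least $r$ over an elementary extension of $B$.
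\end{proposition}

The new solution will be a limit of algebraic points, supplied by the next lemma.

\begin{lemma}\label{lattice}
Suppose that $vB$ is cofinal in $vB(\xi)$. For each $D$ there are $N_D$ points of $X(\bar B)$ satisfying $Y$ with the following property. If $\delta\le D$ and $f,g\in W_\delta$, then (\ref{star}) holds at no fewer than $N_{D-\delta}$ of them.
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{lattice}]
Put $N=N_D$, $O=O_B$ and $L=B(\xi)^h$. Identify the dual of $W_D$ with $B^N$, and write $[y]$ for evaluation at $y$. The formula $Y$ holds near the smooth point $\xi$ of $X$. By the implicit function theorem, its solutions in $X(L)$ are Zariski dense. Let $S$ be the set of vectors in $O_L^N$ of the form $\lambda[y]$, with $y$ such a solution and $\lambda\in L$. By cofinality there is a nonzero $c\in O$ such that the module generated by $S$ contains $t^{-1}cO_L^N$.

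Call a lattice $\Lambda\subseteq O^N$ {\it good} if $\Lambda=cO^N+Oa_1+\dots+Oa_N$, where
$$a_i\equiv\lambda_i[y_i]\pmod{t\Lambda\otimes O_{\bar B}}$$
for some $\lambda_i\in\bar B$ and some solutions $y_i\in X(\bar B)$. This is a definable condition on a basis of $\Lambda$, and $cO^N$ is good. By (T1) there is a good $\Lambda$ whose determinant has least value.

We claim that $S\subseteq\Lambda_L=\Lambda\otimes O_L$. Otherwise, after scaling, some $a'\in S$ lies in $t^{-1}\Lambda_L$ but not in $\Lambda_L$. Since $O_L/t^2=O/t^2$, there is $a\in O^N$ with $a\equiv a'\pmod{t\Lambda_L}$. By model completeness of algebraically closed valued fields, the congruence also holds with $a'$ replaced by a vector $\lambda[y]$ over $\bar B$. Nakayama's lemma allows one of $a,a_1,\dots,a_N$ to be discarded, so $\Lambda+Oa$ is good. This contradicts the choice of $\Lambda$.

It follows that $cO^N\subseteq t\Lambda$, so the $a_i$ form a basis of $\Lambda$. Let $\Lambda^*\subset W_D$ be the dual lattice. Given $f,g\in W_\delta$, not both zero, consider the pairs $(f\phi,g\phi)\in(\Lambda^*)^2$ with $\phi\in W_{D-\delta}$. They form a saturated submodule of rank $N_{D-\delta}$. Evaluating at the $a_i$ and reducing modulo $t$ gives a subspace of $(\Fq^2)^N$ of that dimension.

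The projection of this subspace to the $i$-th factor consists of reductions of multiples of $(f(y_i),g(y_i))$, so it has dimension at most one. Hence at least $N_{D-\delta}$ projections are nonzero. For each such $i$, a multiple of $(f(y_i),g(y_i))$ is congruent modulo $t$ to a nonzero vector over $\Fq$. This gives (\ref{star}) at $y_i$.
\end{proof}

\begin{proof}[\sc Proof of Proposition \ref{sep}]
Let $F=B(\xi)$. We first arrange that $vB$ is cofinal in $vF$. Take an elementary extension $B'$ of $B$ containing a value above $vB$. Let $u$ be its coarsening by the convex hull of $vB$. The residue field $B'u$ is a $t$-field containing $B$. Any tuple in it is a smooth point of its locus, so Hensel's lemma lifts it to a tuple in $B'$ with the same quantifier-free type over $B$. Thus $B$ is existentially closed in $B'u$.

Consequently $B'u$ embeds over $B$ in the smaller field of an elementary extension of the pair $(B,F)$. This makes $\operatorname{Frac}(F\otimes_BB'u)$ a $t$-field, of rank at least $r$ over $B'u$. It is the residue field of the Gauss extension of $u$ to $\operatorname{Frac}(F\otimes_BB')$. Composing the valuations gives a solution field over $B'$, of rank at least $r$, in whose value group $vB'$ is cofinal. Cofinality survives elementary extension of pairs. So we may assume both that $vB$ is cofinal and that $B$ is $\aleph_1$-saturated.

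Apply Lemma~\ref{lattice} for $D=1,2,\dots$ in turn. At stage $D$, add to $Y$ the conditions $x_1\cdots x_r\ne0$ and
$$\sum_{j\le r}a_jv(x_j)\ne\sum_{j\le r}a_jv(y_j)\qquad(a\in\mathbb Z^r,\ 0<\max|a_j|\le D),$$
for every point $y$ chosen at an earlier stage. These conditions can be written over $B$, and $\xi$ satisfies them.

Since $N_{D-\delta}/N_D\to1$, there is a nonprincipal ultrafilter on the resulting sequence of points which contains, for every $f$ and $g$, the set where (\ref{star}) holds. Let $\eta$ be the limit point in the ultrapower of $\bar B$. Then $B(\eta)$ is a solution field. Its rank is at least $r$, because each equation $\sum a_jv(x_j)=\beta$, with $a\ne0$ and $\beta\in vB$, holds at only finitely many terms of the sequence.

It remains to prove separatedness. Let $C\prec B$ be countable, with all the chosen points algebraic over $C$. Whether a quantifier-free formula holds at $(\eta,b)$, for $b$ in $B$, depends only on the type of $b$ over $C$.

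Suppose $e_1,\dots,e_l\in B(\eta)$ have distinct values modulo $vB$, and $f$ lies outside their span. Fix $i$. Whenever $b\in B^l$ and $\gamma\in vB$ satisfy
$$v\Big(f-\sum b_je_j\Big)>\gamma+v(e_i),$$
call the ball $\{c\in B:v(c-b_i)>\gamma\}$ {\it admitted}. Any two admitted balls meet. By saturation, each therefore belongs to a chain of balls definable over $C$, and by (T2) it meets $C$.

The admitted balls have a common point. If not, choose for each element of $C$ an admitted ball which misses it. These countably many balls share a point. An admitted ball missing that point would be contained in all of them, and so would miss $C$.

Let $b_i^*$ be a common point, for each $i$. We claim that $b^*$ maximizes $v(f-\sum b_je_j)$. A better choice $b$ would have $v(f-\sum b_je_j)>v(b_i-b_i^*)+v(e_i)$ for some $i$, giving an admitted ball without $b_i^*$. As the residue field does not grow, the value of $f-\sum b_j^*e_j$ must lie in a new class modulo $vB$. Induction on the dimension completes the proof.
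\end{proof}

\subsection{Approximate Solutions}

\begin{lemma}\label{lift}
Let $F\supseteq B$ be a $t$-field, let $w$ be a coarsening with $w(t)=0$, and let $O\subseteq O'$ be the valuation rings of $w$ on $B$ and $F$. Suppose that $g_1,\dots,g_l\in O[X]$ vanish at a tuple $a$ from $O'$, and let $\nu\ge1$. Then there are a finite tuple $a'$ from $O'$ and a polynomial map $\Phi$ over $O$ such that
$$\Phi(a')=a,\qquad g_i\circ\Phi\in I^\nu\quad(1\le i\le l),$$
where $I$ is the ideal of polynomials over $O$ vanishing at $a'$.
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{lift}]
We have $O=\bigoplus_{i<p}t^iO^p$, so $\Omega_O=O\,dt$. The image of $dt$ in $\Omega_{Fw}$ is nonzero. By (F4), it follows that $O'dt$ is a free submodule of $\Omega_{O'}$ with torsion-free quotient, and that the cotangent complex of $O'/O$ is a flat module in degree zero.

Write $O'=P/J$, where $P$ is a polynomial ring over $O[X]$ and $X$ maps to $a$. Then $J/J^2$ is a pure submodule of $\Omega_{P/O}\otimes O'$. The linear system $\sum_j\partial_jg_i(a)z_j=dg_i$ has the solution $z_j=dX_j$, so it also has a solution in $J/J^2$. Lifting this to $J$ gives $g_i(X-z)\in J^2$. Only finitely many variables occur, so the case $\nu=2$ is proved.

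In general, the relations $g_i\circ\Phi\in I^\nu$ involve finitely many elements of $I$. Applying the case $\nu=2$ to those elements, and composing, doubles $\nu$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The main step raises the rank at a bounded cost.

\begin{proposition}\label{raise}
Suppose $Y$ has a separated solution field $F$ of transcendence degree $n$ and rank $r<n$. Put $m=p^{9(n+1)!}$. Then, for some elementary extension $B'$ of $B$, it has a solution field of rank at least $r+1$ over $(B')^{1/m}$, with $t^{1/m}$ in place of $t$.
\end{proposition}

The proof occupies the next five subsections. We pass a curve through many independent copies of $\xi$. Its degree and genus are proportional to the number of copies, so it has bounded complexity near one of them. We then move away from that copy along the curve.

\subsection{Definition of $w$}
Let $F'\supseteq B$ be a $t$-field. Suppose that $vF$ and $vF'$ lie in an ordered group with least positive element $1$, and that they intersect in $vB$. The rule
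\begin{equation}\label{tensor}
v\Big(\sum e_i\otimes b_i\Big)=\min_i\,(ve_i+vb_i),
\end{equation}
for $e_i\in F$ with distinct values modulo $vB$, makes $\operatorname{Frac}(F\otimes_BF')$ a $t$-field which is separated over $F'$.

Choose an elementary extension $B'$ and an order embedding $\iota:vF\to vB'$ over $vB$. Give $G=vF/vB$ any ordering. Order $vB'\oplus G$ by placing the positive elements of $G$ above $\mathbb Z$ and below all other positive elements of $vB'$. Embed $vF$ by $\gamma\mapsto(\iota\gamma,\gamma+vB)$, and use (\ref{tensor}) to replace $B,F$ by $B',FB'$. Now $vF=vB\oplus G$, and $H_0=\mathbb Z\oplus G$ is convex.

For the coarsening by $H_0$, the residue extension has transcendence degree $r$. Indeed, if two elements of the original field have the same class in $G$, separatedness shows that their ratio is $b(1+\epsilon)$, with $b$ in the original ground field and $v\epsilon>\mathbb Z$. After the extension, $v\epsilon>H_0$. So every residue is algebraic over those obtained by scaling the first $r$ coordinates of $\xi$.

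Let $\Sigma\subset F^*$ consist of the nonzero coordinates of $\xi$ and the nonzero values at $\xi$ of the polynomials in $Y$. A {\it chart} consists of
\begin{itemize}
\item generators $x=(x_0,\dots,x_n)$ of $F/B$ lying in $O_F$;
\item a polynomial $g$ over $O_B$, irreducible over $B$, with $g(x)=0$ and $\partial_0g(x)\ne0$;
\item an expression $bP(x)/P'(x)$ for each element of $\Sigma$, with $b\in B$ and $P,P'$ polynomials over $O_B$.
\end{itemize}
Call $\partial_0g$ and the various $P,P'$ its {\it test polynomials}. The largest of their valuations at $x$ is the {\it height} of the chart. Charts exist because $F/B$ is separable.

Let $H$ be the convex subgroup generated by $H_0$ and by those $\gamma$ all of whose multiples are less than the height of every chart. Let $w$ be the coarsening by $H$, and put $\Gamma=wB=wF$. Then
\begin{equation}\label{small}
\operatorname{trdeg}(Fw/Bw)<n.
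\end{equation}
This has been shown if $H=H_0$. Otherwise no height lies in $H$, and $H\cap vB$ is cofinal in $H$. Suppose (\ref{small}) fails, and lift a separating transcendence basis of $Fw/Bw$ to $x_1,\dots,x_n$. By (F1), $(F,w)$ is unramified over $B(x_1,\dots,x_n)$. Its valuation ring is therefore a localization of a standard \'etale algebra \cite[Chapters V and X]{ray}, whose generator we call $x_0$. This provides $g$ and test polynomials, all $w$-integral, with the test polynomials taking $w$-unit values at $x$. Scaling by constants with values in $H$ produces a chart with height in $H$, a contradiction.

From now on $w$ is the valuation in use unless $v$ is named. We write $a\approx b$ for $w(a-b)>w(a)$. This implies $v(a)=v(b)$.

\subsection{Definition of the Curve}
Take $D$ large, and put $N=N_D$ and $s=N-n+1$. Use (\ref{tensor}) to form a $t$-field $B(\xi_1,\dots,\xi_s)$ from $s$ independent copies of $\xi$. Its value group is $vB\oplus G^s$, with $G^s$ ordered lexicographically and placed as before. The valuation $w$ extends to it with value group $\Gamma$. The residue field is generated by $s$ algebraically independent copies of $Fw$.

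Adjoin roots to enlarge the value group of $v$ to a $\mathbb Z$-group, and let $L$ be a maximal immediate extension of the result. Then $L$ is a $t$-field, $(L,w)$ is henselian and defectless with value group $\Gamma$, and $k=Lw$ has $p$-basis $t$.

Embed $X$ in $\mathbb P^{N-1}$ by $W_D$. Let $\Pi$ be the span of $\xi_1,\dots,\xi_s$, and let $E$ be the field generated over $B$ by the ratios of its Pl\"ucker coordinates. A generic linear section of a nondegenerate geometrically integral variety, if nonempty, is reduced and spans the linear space which cuts it out. Therefore $\Pi$ is a generic subspace of codimension $n-1$. By Bertini's theorem it cuts the closure of $X$ in a geometrically integral curve $C$, and each $\xi_i$ is a generic point of $C$ over $E$.

If $X$ has degree $d$ in its original embedding, its Hilbert polynomial gives
$$N\sim dD^n/n!,\qquad \deg C=dD^n,\qquad p_a(C)=\tfrac12(n-1)dD^n+O(D^{n-1}).$$
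Put $c=(n+1)!$. For large $D$,
\begin{equation}\label{budget}
\deg C\le c(s-1),\qquad p_a(C)\le c(s-1).
\end{equation}

Next we show that $\bar E(\xi_i)/\bar E$ is immediate. By separatedness, $W_D$ has a basis of $w$-units with linearly independent residues. In these coordinates $\xi$ reduces to the generic point of a nondegenerate geometrically integral variety $Z\subseteq\mathbb P^{N-1}$ over $Bw$. Since $N>1$, its dimension is positive. For large $D$, the field $Fw$ is algebraic over the function field of $Z$.

The reductions $\bar\xi_i$ are independent generic points of $Z$, and $s\le N-\dim Z$ by (\ref{small}). They are thus linearly independent, and their span lies in a generic subspace of codimension $\dim Z$. So it meets $Z$ in a finite set. This span is the reduction of $\Pi$, and is defined over $Ew$. Hence all the $\bar\xi_i$ are algebraic over $Ew$, which proves the assertion.

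\subsection{The Discs}\label{discs}
Fix $i$ for the moment. By (F2), the henselization of $\bar E(C)$ at $\xi_i$ is $\bar E(u)^h$ for some $u\in\bar E(C)$. Put $\tilde u=u-u(\xi_i)$ and
$$\Gamma_i=\{w(u(\xi_i)-a):a\in\bar E\}.$$
This is an initial segment of $\Gamma$ without a greatest element.

For sufficiently large $\gamma\in\Gamma_i$, Hensel's lemma defines a branch of $C$ through $\xi_i$, which $u$ identifies with the disc $w(\tilde u)\ge\gamma$. We take $\gamma$ so large that the coordinates of $X$ have no poles there. A nonzero $f\in\bar L(C)$ without poles on the disc satisfies
\begin{equation}\label{prep}
f\approx b\prod_\alpha(u-\alpha)
\end{equation}
away from its zeros, where $b\in\bar L^*$ and $\alpha$ runs through the zeros in the disc, with multiplicity. Over a complete field of rank one this is Weierstrass preparation. For bounded degrees it is a first-order statement, so it holds over every algebraically closed valued field.

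Call the set where $w(\tilde u)>\Gamma_i$ the {\it core}. Each nonzero $f\in\bar E(C)$ satisfies $f\approx f(\xi_i)$ on some disc of the above kind, and therefore on the core. As the $\bar\xi_i$ are distinct, the $s$ cores are disjoint.

Define a valuation $w_i$ on $\bar L(C)$ as the Gauss valuation in $\tilde u$ on this branch, with radius chosen as follows.
\begin{itemize}
\item[(A)] If $\Gamma\setminus\Gamma_i$ has a least element, this is $w_i(\tilde u)$.
\item[(B)] Otherwise $w_i(\tilde u)$ is a new value, lying above $\Gamma_i$ and below $\Gamma\setminus\Gamma_i$.
\end{itemize}
The $w_i$ are distinct. By (\ref{prep}), a different choice of $u$ changes $\tilde u$ only by a constant factor, up to $\approx$, on a small enough disc. So $w_i$ is independent of $u$. Since $\xi_i$ is $L$-rational, $w_i$ is invariant under $\operatorname{Aut}(\bar L/L)$. It is therefore the only extension of its restriction to $L(C)$.

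Choose $h\in W_D\otimes L$ which vanishes at $\xi_1,\dots,\xi_{s-1}$ but not at $\xi_s$. Let $\mu_i$ be its number of zeros in the $i$-th core. In case (A), let $g_i$ be the genus of the residue field of $(L(C),w_i)$. In case (B), put $g_i=0$. By (\ref{budget}) and (F3), both $\sum\mu_i$ and $\sum g_i$ are at most $c(s-1)$. We may therefore fix $i<s$ with
\begin{equation}\label{bounded}
1\le\mu_i\le3c,\qquad g_i\le3c.
\end{equation}
Write $w$ for $w_i$, extended to an algebraic closure of $L(C)$. In case (A), scale $h$ to be a unit. By (\ref{prep}) and (F1), the degree of $\bar L(C)^h$ over $\bar L(h)^h$ is $\mu_i$. By the uniqueness just noted, and (F1) again,
\begin{equation}\label{local}
L(C)^h/L(h)^h\mbox{ is defectless of degree }\mu_i.
\end{equation}

\begin{lemma}\label{approx}
There are an element $z$, algebraic over $L(C)$, and an element $\pi\in B^*$ with $w(\pi)>0$, with the following properties. Every $a\in L(C)$ with $w(a)\ge0$ satisfies
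$$w(a-\alpha)>2w(\pi)\quad\mbox{for some }\alpha\in L^{1/m}(z)^h.$$
In case (A) the residue of $h$ is a polynomial in that of $z$. In case (B), $w(z)\notin\Gamma$.
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{approx}]
Let $\kappa$ be the residue field of $L(C)$ and let $k_1$ be the algebraic closure of $k$ in $\kappa$. The uniqueness of the extension to $\bar L(C)$ shows that $k_1/k$ is purely inseparable. Its degree is at most $3c$, by (\ref{local}).

In case (A), $\kappa$ lies in a rational function field over $\bar k$ in which $\bar h$ is a polynomial. Because $[k_1:k_1^p]=p$, the extension $\kappa/k_1$ is regular. Its curve has geometric genus zero. Replacing the constant field by its $p$-th root lowers the genus, unless the curve is already smooth. After at most $3c$ such steps we have a smooth conic. On it $\bar h$ has a single geometric pole, of degree at most $3c$, which becomes rational after at most $3c$ further steps. Since $m=p^{9c}$, we get $\kappa k^{1/m}=k^{1/m}(\bar z)$, with $\bar h$ a polynomial in $\bar z$. Lift that polynomial to one of the same degree over $L^{1/m}$, and choose $z$, with residue $\bar z$, at which it takes the value $h$.

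In case (B), $\kappa=k_1$ and the value group is $\Gamma\oplus\mathbb Z\,w(y)$ for some $y\in L(C)$. We may assume $h\approx by^j$, with $b\in L^{1/m}$ and $j\ge1$. Choose $z\approx y$ with $bz^j=h$.

In either case $L^{1/m}(z)$ contains $L(h)$, and each nonzero element of $L(C)^h$ is $\approx$ to one of its elements. By (\ref{local}), there is a valuation basis $b_j$ of $L(C)^h$ over $L(h)^h$. Choose $b_j'\approx b_j$ in $L^{1/m}(z)$. Replacing $b_j$ by $b_j'$ in the expansion of $a$ causes an error of value at least $\min_jw(b_j'/b_j-1)>0$. This exceeds some positive element of $\Gamma$; in case (B), use that neither side of the cut has an endpoint. Choose $\pi$ accordingly.
\end{proof}

\subsection{Leaving the Core}
The element $\pi$ is now fixed. Since $v(\pi)>H$, there are $\nu\ge1$ and a chart of height at most $\nu v(\pi)$. For each test polynomial write $P(x)=c_Pa_P$, with $c_P\in B$ and $w(a_P)=0$. Apply Lemma~\ref{lift}, with exponent $2\nu+1$, to the tuple $a=(x,(a_P))$ and the relations
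\begin{equation}\label{relations}
g(X)=0,\qquad P(X)-c_PX_P=0.
\end{equation}
We obtain $a'$ and $\Phi$. Regard the entries of $a'$ as functions on $C$. Choose $\gamma_0\in\Gamma_i$ so that each nonzero entry $f$ of $a$ or $a'$ satisfies $f\approx f(\xi_i)$ on the disc $w(\tilde u)\ge\gamma_0$.

\begin{lemma}\label{leave}
In some valued extension of $\bar L$ there are a point $\zeta$ of this disc and an element $z'$ with $w(z')\notin\Gamma$, such that
\begin{itemize}
\item $w(a'(\zeta)-\alpha)>2w(\pi)$, entry by entry, for some tuple $\alpha$ from $M=L^{1/m}(z')^h$;
\item $w(\phi(\zeta))\notin\Gamma$ for some $\phi\in B[x_1,\dots,x_n]$.
\end{itemize}
\end{lemma}

\begin{proof}[\sc Proof of Lemma \ref{leave}]
Start with the generic point of $C$ and the approximations given by Lemma~\ref{approx}. In case (A), refine $w$ by a place of the residue field over $\bar k$ at which $\bar h$ has a pole. This preserves strict inequalities. In both cases we now have $w(z)\notin\Gamma$, while $w(\tilde u)$ lies between $\Gamma_i$ and its complement. Moreover $w(\tilde u)$ is a nonconstant affine function of $w(z)$, with rational slope and constant term in $\Gamma$.

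The approximations are values at $z$ of functions definable over $L^{1/m}$ in the algebraically closed valued field, and they satisfy separable equations over $L^{1/m}(z)$. These equations, the existence of a point of the disc satisfying the required inequalities, and the affine relation together form one formula in $z$ over $\bar L$. By quantifier elimination, it holds for every $z'$ whose value is outside $\Gamma$ and inside a suitable interval about $w(z)$, with endpoints in $\Gamma\cup\{\pm\infty\}$. The resulting approximations are definable and separable over $L^{1/m}(z')$, so they lie in its henselization. As $\Gamma_i$ has no greatest element, we can arrange that $w(\tilde u(\zeta))$ is outside $\Gamma$ and smaller than some element of $\Gamma_i$.

Then $w(u(\zeta)-b)\notin\Gamma$ for some $b\in\bar E$. Also $\zeta$ is a generic point of $C$ over $\bar L$, so $\Pi$ is spanned by $\zeta$ and the $\xi_j$ with $j\ne i$. Thus the field
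$$B_1(\zeta),\qquad B_1=B(\xi_j:j\ne i),$$
contains $E$, and has a value outside $\Gamma$.

Suppose that $f(\zeta)\approx f(\xi_i)$ for every nonzero polynomial function $f$ on $X$ over $B$. By (\ref{tensor}) the same would hold over $B_1$, and $B_1(\zeta)$ would have value group $\Gamma$. So the relation fails for some $f$. Now (\ref{prep}) shows that $w(f(\zeta))\notin\Gamma$. Finally $F$ is algebraic over $B(x_1,\dots,x_n)$ and $\Gamma$ is divisible, which gives $\phi$.
\end{proof}

\subsection{The New Solution}
The field $B(\zeta)$ need not be a $t$-field, so we replace $\zeta$ by a nearby point. Put $Q=\phi\circ\Phi$, so that $Q(a'(\zeta))=\phi(\zeta)$, and expand $Q(\alpha+U)=\sum_JQ_JU^J$ over $M$.

If $w(Q_0)<w(Q_J)+2|J|w(\pi)$ for all $J\ne0$, then $w(Q(\alpha))=w(\phi(\zeta))$, and we put $b=\alpha$. Otherwise adjoin indeterminates $U_j$ with values $2w(\pi)-\epsilon_j$, where the $\epsilon_j$ are independent positive infinitesimals over $wM$, and put $b=\alpha+U$. A nonconstant term then dominates the expansion. In both cases
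\begin{equation}\label{newvalue}
w(Q(b))\notin\Gamma,\qquad b\equiv a'(\zeta)\pmod\pi.
\end{equation}
The field $M'=M(b)^h$ has residue field $k^{1/m}$. Composing $w$ with the valuation induced by $v$ on this residue field makes $M'$ a $t^{1/m}$-field containing $L^{1/m}$.

By Lemma~\ref{lift}, $\Phi(b)$ is congruent to $a(\zeta)$ modulo $\pi$, and it satisfies (\ref{relations}) modulo $\pi^{2\nu+1}$. Since $w(c_P)\le\nu w(\pi)$, each test polynomial takes a value $\approx P(x(\xi_i))$ there. Hensel's lemma now changes the coordinate $x_0$ by a multiple of $\pi^{\nu+1}$ to give an exact zero $x'$ of $g$ in $M'$. We still have $P(x')\approx P(x(\xi_i))$ for every test polynomial.

The chart therefore yields a point $\xi'\in X(M')$ with $f(\xi')\approx f(\xi_i)$ for all $f\in\Sigma$. So $\xi'$ solves $Y$, and $B^{1/m}(x')$ is a solution field. The first $r$ coordinates of $\xi'$ have $v$-values in $vL$ which are independent over $vB$. By (\ref{newvalue}), the element $\phi(x')=Q(b)$ has $v$-value outside $\mathbb Q\otimes vL$. Hence the rank is at least $r+1$, and Proposition~\ref{raise} is proved.\qed

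\subsection{Existential Closedness}

\begin{proof}[\sc Proof of Theorem \ref{main}]
Let $Y$ be the quantifier-free part of the sentence. It has a solution field over $B$.

Suppose first that some solution field $F$ has rank equal to its transcendence degree. Then $vF/vB$ is finitely generated and free. Choose $x_1,\dots,x_r\in F$ whose values form a basis. The extension $F^h/B(x)^h$ is finite and immediate, so it is trivial by (F1). In an elementary extension of $B$, choose elements whose values satisfy the same linear inequalities over $vB$ as the $v(x_j)$. This embeds $B(x)^h$ over $B$, so $Y$ has a solution in $B$.

In general, Propositions~\ref{sep} and~\ref{raise} either lead to this situation or increase the rank. Frobenius shows that $B^{1/m}$, with uniformizer $t^{1/m}$, is again a model of $T$, so the step can be repeated. The rank increases at most $n$ times, each at a cost of at most $9(n+1)!$ in the exponent. Elementary extensions are compatible with taking $p$-th roots. Thus $Y$ has a solution in $B^{1/p^e}$.
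\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{exact}]
Let $n$ be the transcendence degree and put $m=p^e$. Apply Theorem~\ref{main} to $F^m/B^m$, with uniformizer $t^m$. By compactness, $F^m$ embeds over $B^m$ in an elementary extension of $B$. The hypothesis $[F:F^p]=p$ gives $F=F^m(t)$. So the embedding extends to $F$, fixing $t$ and hence $B$. It respects the valuation because $F/F^m$ is purely inseparable.
\end{proof}

\subsection{Universal Formulas}

\begin{proof}[\sc Proof of Corollary \ref{sandwich}]
Let $\Psi(x)$ be the set of universal formulas which follow from $\varphi(x)$ in all $t$-fields. If a tuple $a$ in a model $B$ of $T$ satisfies $\Psi$, the diagram lemma embeds $B$ in a $t$-field where $\varphi(a)$ holds. The $n$ witnesses generate an extension of transcendence degree at most $n$. Theorem~\ref{main} then gives $B^{1/p^e}\models\varphi(a)$.

On raising to the power $p^e$, this last statement becomes a formula $\varphi'(a)$ in $B$. By compactness, $T$ proves $\psi\to\varphi'$ for some $\psi\in\Psi$. Both $T$ and $\Psi$ are recursively enumerable, so a search through proofs finds such a $\psi$.
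\end{proof}

\end{document}
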